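\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\calt}{{\mathcal T}}
\newcommand{\KH}{{K\!H}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Groups of rational homological dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
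Let $G$ be a group whose finite subgroups have bounded order. We prove that $G$ has
homological dimension $\le 1$ over $\bbQ$ if and only if it is locally virtually free.
Thus a torsion-free group of homological dimension $\le 1$ over any ring of
characteristic zero is locally free. Kropholler, Linnell and L\"uck proved this over
$\bbZ$ assuming the Atiyah Conjecture, which we do not assume. It even suffices that
the trivial module $\bbQ$ embeds in a $\bbQ G$-module of flat dimension $\le 1$.
As an application we answer a question of Fluch, Gandini and Nucinkis about Bredon homology.

\smallskip\noindent
Key words: homological dimension, virtually free group, skew group ring, homotopy $K$-theory.\\
Mathematics Subject Classification 2020: 20J05, 20E08, 16S35, 19D35.
\end{abstract}


\section{Notation}

Let $G$ be a group and $k$ a ring. We write $\hd_k G\le 1$ if $H_2(G;M)=0$ for all
$kG$-modules $M$. The ring $k$ has \emph{characteristic zero} if it contains $\bbZ$.
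A group is \emph{locally (virtually) free} if all its finitely generated subgroups are
(virtually) free. The inequality $\hd_\bbQ G\le 1$ says that $\bbQ$ has flat dimension
$\le 1$ over $\bbQ G$, so it implies the following condition.
\begin{itemize}
\item[$(*)$] The trivial module $\bbQ$ is a submodule of a $\bbQ G$-module of flat dimension $\le 1$.
\end{itemize}

Modules are left modules, matrices act from the right on rows, and $\otimes$ means
$\otimes_\bbQ$. A matrix $C$ is \emph{regular} over a ring if $CXC=C$ for some matrix
$X$ over that ring. Equivalently, its row space is a direct summand, or its cokernel
is projective.

If $G$ acts on a commutative $\bbQ$-algebra $D$, then $D\rtimes G$ is the skew group ring.
For a square matrix $p$ over $D\rtimes G$, let $\tau(p)\in D$ be the coefficient of
$1\in G$ in the sum of its diagonal entries. If $Y$ is a $\bbQ G$-module and $N$ is a
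$D\rtimes G$-module, then $D$ acts on $Y\otimes N$ through $N$ and $G$ acts diagonally.
This module is free if $N$ is free, and hence projective if $N$ is projective.
We denote by $I$ the augmentation ideal of $\bbQ G$, and by $\calb$ the algebra of all
functions $G\to\bbQ$ with the action $(gb)(x)=b(g^{-1}x)$.
The set of locally constant functions from a compact space $\Omega$ to $D$ is $C(\Omega,D)$.


\section{Review of Bieri's Conjecture}

Groups of cohomological dimension $\le 1$ over $\bbZ$ are free, by Stallings~\cite{Stallings}
and Swan~\cite{Swan}. Dunwoody~\cite{Dunwoody} treated other coefficient rings. In
particular, he showed that a finitely generated group of cohomological dimension $\le 1$
over $\bbQ$ is virtually free. The homological analogue of the first result is attributed
to Bieri (see \cite{DL} and \cite[Conjecture II.11]{BK}).

\begin{conjecture}[Bieri]\label{con:Bieri}
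If $\hd_\bbZ G\le 1$, then $G$ is locally free.
\end{conjecture}

Kropholler, Linnell and L\"uck \cite[Theorem 2]{KLL} proved this for groups satisfying
the Atiyah Conjecture. They use the integrality of von Neumann dimensions to show that a
relation module is finitely generated. Their theorem now covers all locally indicable
groups, by \cite{JL}. Dicks and Linnell~\cite{DL} settled the case of two-generator left
orderable groups, and Emmanouil and Talelli~\cite{ET} obtained further cases.

Over $\bbQ$ the torsion must be restricted. As Bridson and Kropholler~\cite{BK} point out,
the lamplighter group $\bbZ/2\wr\bbZ$ has $\hd_\bbQ=1$, although it is finitely generated
and not virtually free. They describe the elementary amenable case in
\cite[Proposition II.12]{BK}. Fluch, Gandini and Nucinkis~\cite{FGN} showed that a finitely
generated group with $\hd_\bbQ=1$ is virtually free if it has a non-trivial finitely
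generated free normal subgroup. They also asked whether every group of type Bredon-$FP_1$
and Bredon homological dimension one, for the family of finite subgroups, is virtually
free \cite[Question 5.1]{FGN}.

The modules in $(*)$ are weak characteristic modules in the sense of \cite{KS}, and $(*)$
amounts to Gorenstein homological dimension $\le 1$ over $\bbQ$. We shall not need this
interpretation.


\section{Results}

\begin{theorem}\label{the:main}
Let $G$ be a group whose finite subgroups have bounded order. The following are equivalent.
\begin{enumerate}
\item $G$ is locally virtually free;
\item $\hd_\bbQ G\le 1$;
\item $\hd_k G\le 1$ for some ring $k$ of characteristic zero;
\item $G$ satisfies $(*)$.
\end{enumerate}
\end{theorem}

So a finitely generated group with $\hd_\bbQ\le 1$ either is virtually free or has
arbitrarily large finite subgroups. The lamplighter group shows that the second case occurs.

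\begin{corollary}\label{cor:torsionfree}
Let $k$ be a ring of characteristic zero. A torsion-free group $G$ has $\hd_k G\le 1$ if
and only if it is locally free. In particular, Conjecture~\ref{con:Bieri} is true.
\end{corollary}

\begin{corollary}\label{cor:Bredon}
A finitely generated group with finitely many conjugacy classes of finite subgroups and
Bredon homological dimension $\le 1$ is virtually free. In particular,
\cite[Question 5.1]{FGN} has a positive answer.
\end{corollary}

The proof depends on characteristic zero. We do not know whether
Corollary~\ref{cor:torsionfree} holds for $k={\mathbb F}_p$.


\section{Proofs}

As in \cite{KLL}, an integrality statement forces an ascending chain to stop. In place of
the Atiyah Conjecture we use idempotents over $F\rtimes G$, where $F$ is a rational function
field. Lemmas~\ref{lem:kernel} and~\ref{lem:integral} turn a chain of annihilators over
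$\bbQ G$ into orthogonal idempotents over $F\rtimes G$, and bound the denominators of their
traces. The bound comes from a group acting on a product of trees and from a signed invariant
measure on a space of colourings.

Suppose that $G$ is generated by $x_1,\dots,x_s$. A \emph{cover} of $G$ is a group $\Gamma$
presented by these generators and finitely many of the relators of $G$. We write
$\gamma\mapsto\bar\gamma$ for the projection to $G$. Since $G$ is the directed colimit of its
covers, any finite set of matrices over $D\rtimes G$, together with finitely many identities
between them, lifts to $D\rtimes\Gamma$ for some cover $\Gamma$.

Identify $\bbQ G^s$ with the $1$-chains of the Cayley graph. Let $P$ be the kernel of the
boundary map $\partial\colon\bbQ G^s\to I$, and let $P_\Gamma\subseteq P$ be the submodule
generated by the relator loops of $\Gamma$. Then $P$ is the directed union of the $P_\Gamma$.
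For a $\bbQ G$-module $Y$, cocycles $\Gamma\to Y$ correspond to homomorphisms
$\bbQ G^s/P_\Gamma\to Y$, and cocycles $G\to Y$ correspond to homomorphisms $I\to Y$.

\begin{lemma}\label{lem:cocycle}
Let $G$ be finitely generated and satisfy $(*)$, and let $\Gamma$ be a cover. There are a free
$G$-set $E=G\times J$ with $J$ finite, a cocycle $c\colon\Gamma\to\bbZ E$, and a $\bbQ G$-map
$\Lambda\colon\bbQ E\to\calb\otimes I$ such that
$$\Lambda(c(\gamma))=1\otimes(\bar\gamma-1)\qquad\text{for all }\gamma\in\Gamma.$$
For each $w\in\bbZ E$ the subgroup $\{\bar\gamma\mid c(\gamma)+\bar\gamma w=w\}$ of $G$ is finite.
\end{lemma}

\begin{proof}
Let $Y\supseteq\bbQ$ have flat dimension $\le 1$. The kernel $Y\otimes I$ of
$Y\otimes\bbQ G\to Y$ is flat. As $\bbQ G^s/P_\Gamma$ is finitely presented, the composite
$\bbQ G^s/P_\Gamma\to I\to Y\otimes I$ factors through a finitely generated free module $\bbQ E$.
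The first factor defines $c$. After rescaling the basis, all $c(x_i)$, and hence all values
of $c$, lie in $\bbZ E$. Choose a linear form $\eta$ on $Y$ with $\eta(1)=1$. Then
$y\mapsto(x\mapsto\eta(x^{-1}y))$ is a $G$-map $Y\to\calb$ taking $1$ to $1$. Composing the
second factor with the induced map $Y\otimes I\to\calb\otimes I$ gives $\Lambda$.

If $c(\gamma)+\bar\gamma w=w$, then $\bar\gamma$ fixes $1\otimes 1+\Lambda(w)\in\calb\otimes\bbQ G$.
This element has augmentation $1\in\calb$, so its support in $G$ is finite and non-empty.
The stabilizer of such a set is finite.
\end{proof}

With these data, let $F=\bbQ(t_e\mid e\in E)$, where $gt_e=t_{ge}$, and write $t^v$ for the
Laurent monomial with exponent $v\in\bbZ E$. Put
$$S=F\rtimes G,\qquad S'=(\calb\otimes F)\rtimes G.$$
There is a ring homomorphism
$$\alpha\colon\bbQ\Gamma\to S,\qquad\alpha(\gamma)=t^{c(\gamma)}\bar\gamma,$$
modelled on the Magnus embedding. The next proof adapts the principle that a connection
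splits the Atiyah extension~\cite{Atiyah}.

\begin{lemma}\label{lem:kernel}
Let $A$ be an $m\times n$ matrix over $\bbQ\Gamma$. The kernel of $\alpha(A)\colon S^m\to S^n$
is the row space of a finite matrix over $S$ which is regular over $S'$.
\end{lemma}

\begin{proof}
Let $L\subseteq F$ be the subfield generated by the $t^{c(\gamma)}$ with $\bar\gamma=1$. It is
$G$-stable. Let $R\subseteq S$ be the subring generated by $L$ and $\alpha(\Gamma)$. Choosing
a lift $\gamma_g$ of each $g\in G$, we have $R=\bigoplus_gL\alpha(\gamma_g)$. A basis of $F$
over $L$ is a basis of $S$ as a right $R$-module, and a basis of $\calb$ over $\bbQ$ is a basis
of $S'$ as a right $S$-module.

Let $M$ be the cokernel of $\alpha(A)$ over $R$. For a $\bbQ G$-module $Y$, the space $Y\otimes M$
is an $R$-module, with $L$ acting on $M$ and $\Gamma$ acting diagonally. The module
$\bbQ G\otimes M\cong R\otimes_LM$ is free because $L$ is a field. Hence $\bbQ E\otimes M$ is free too.

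Consider the $G$-equivariant derivation
$$\delta\colon F\to\bbQ E\otimes F,\qquad
\delta(f)=\sum_e e\otimes t_e\frac{\partial f}{\partial t_e}.$$
Since $\delta(t^v)=v\otimes t^v$, it maps $L$ into $\ker(\Lambda)\otimes L$. Choose an $L$-basis
$(m_i)$ of $M$ and define $\nabla\colon M\to\ker(\Lambda)\otimes M$ by
$\nabla(\sum f_im_i)=\sum\delta(f_i)m_i$. It satisfies $\nabla(fz)=f\nabla(z)+\delta(f)z$ for
$f\in L$ and $z\in M$. By equivariance of $\delta$, so does $\gamma\nabla\gamma^{-1}$ for each
$\gamma\in\Gamma$. Therefore
$$\sigma(\gamma)(z)=c(\gamma)\otimes z+\gamma\nabla(\gamma^{-1}z)-\nabla(z)$$
defines an element $\sigma(\gamma)\in\Hom_L(M,\bbQ E\otimes M)$. The conjugation action of
$\Gamma$ on this space factors through $G$, and $\sigma$ is a cocycle for it. If $\bar\gamma=1$
and $v=c(\gamma)$, then
$$\gamma\nabla(\gamma^{-1}z)=t^v\nabla(t^{-v}z)=\nabla(z)-v\otimes z,$$
so $\sigma(\gamma)=0$. Thus $\sigma$ is a cocycle on $G$, and
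$(g-1)\otimes z\mapsto\sigma(g)(z)$ is an $R$-map $I\otimes M\to\bbQ E\otimes M$. Its composite with
$$\bbQ E\otimes M\xrightarrow{\Lambda\otimes\id}\calb\otimes I\otimes M
\longrightarrow S'\otimes_R(I\otimes M)$$
is the canonical map $y\mapsto 1\otimes y$. By adjunction, the identity of
$S'\otimes_R(I\otimes M)$ factors through a free $S'$-module, so this module is projective.

Apply the exact functor $S'\otimes_R-$ to $0\to I\otimes M\to\bbQ G\otimes M\to M\to 0$.
We find that the cokernel of $\alpha(A)$ over $S'$ has projective dimension $\le 1$. The image
of $\alpha(A)$ over $S'$ is therefore projective, and its kernel is a direct summand of $(S')^m$.
This kernel is $S'\otimes_SK$, where $K$ is the kernel over $S$. It is generated by finitely many
elements of $K$, and these generate $K$ by faithful flatness. Take them as the rows of the matrix.
\end{proof}

For a finite symmetric set $\Sigma\subseteq G\setminus\{1\}$, put $q=(|\Sigma|+1)^2$ and
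$$\Omega_\Sigma=\{\omega\colon G\to\{1,\dots,q\}\mid
\omega(g)\ne\omega(gx)\text{ for all }g\in G,\ x\in\Sigma\}.$$
This is the compact space of proper $q$-colourings of the graph with vertex set $G$ and edges
$\{g,gx\}$. The group acts by $(g\omega)(x)=\omega(g^{-1}x)$. The following lemma extends the
nerve argument used for chessboard complexes in \cite{BLVZ}.

\begin{lemma}\label{lem:acyclic}
Let $Y$ be a finite graph with degrees $\le r$ and with a finite list $\ell(y)$ of colours at
each vertex. Let $\Delta$ be the simplicial complex whose simplices are the partial proper
colourings from these lists. Let $Z$ be a set of vertices such that
$$|\ell(y)|\ge(r+1)(\deg_Z(y)+1)\qquad\text{for all }y\in Z,$$
where $\deg_Z$ counts neighbours in $Z$. Then $\widetilde H_i(\Delta;\bbZ)=0$ for $i\le|Z|-2$.
\end{lemma}

\begin{proof}
We use induction on $|Z|$, the case $Z=\emptyset$ being vacuous. Pick $y\in Z$. Since
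$|\ell(y)|>r$, the closed stars of the vertices $(y,a)$ with $a\in\ell(y)$ cover $\Delta$.
By the Mayer--Vietoris spectral sequence for augmented chains, it suffices to show that an
intersection of $k$ of these stars has no reduced homology in degrees $\le|Z|-k-1$.

For $k=1$ the intersection is a cone. For $k\ge 2$ it is the complex associated with
$Y\setminus\{y\}$, where the $k$ colours are deleted from the lists of the neighbours of $y$.
If $k\le r+1$, the hypothesis holds for $Z\setminus\{y\}$, which gives vanishing in degrees
$\le|Z|-3$. If $k\ge r+2$, remove both $y$ and its neighbours from $Z$. The hypothesis holds
for the remaining set, which gives vanishing in degrees $\le|Z|-r-3$. In each case this is enough.
\end{proof}

\begin{lemma}\label{lem:measure}
Let $G$ be a countable group, the orders of whose finite subgroups divide $d$. Suppose that the
normalizer of each non-trivial finite subgroup is locally virtually free. Then for every
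$\Omega=\Omega_\Sigma$ there is a $G$-invariant homomorphism
$$\nu\colon C(\Omega,\bbZ)\to d^{-4d}\bbZ\qquad\text{with }\nu(1)=1.$$
\end{lemma}

\begin{proof}
Put $M=C(\Omega,\bbZ)/\bbZ$. It suffices to show that $d^{4d}$ annihilates $\Ext^1_{\bbZ G}(M,\bbZ)$,
since then multiplication by $d^{4d}$ on $\bbZ$ extends to a $G$-map $C(\Omega,\bbZ)\to\bbZ$.

\emph{Step 1: a filtration of $M$.}
For finite $Y\subseteq G$, let $C_Y$ be the group of integer functions on the set of proper
$q$-colourings of $Y$. Every such colouring extends to $G$, so $C(\Omega,\bbZ)$ is the colimit
of the $C_Y$. Let $C_{\partial Y}$ be the colimit of the $C_{Y'}$ over $Y'\subsetneq Y$. We claim
that $\iota_Y\colon C_{\partial Y}\to C_Y$ is split injective over $\bbZ$ for $Y\ne\emptyset$.

The group $C_{\partial Y}$ is built from $C_\emptyset=\bbZ$ by successive pushouts along the
$\iota_{Y'}$. By induction on $|Y|$ it is finitely generated and free, so we need only show that the
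dual of $\iota_Y$ is onto. Write $Y=\{y_0,\dots,y_n\}$. A linear form on $C_{\partial Y}$ is a
family $(\mu_{Y'})_{Y'\subsetneq Y}$ of integral combinations of proper colourings, compatible
with restriction. The chain $\sum_i(-1)^i\mu_{Y\setminus\{y_i\}}$ is a reduced $(n-1)$-cycle in
the complex of partial colourings of $Y$. By Lemma~\ref{lem:acyclic}, with $Z=Y$ and $r=|\Sigma|$,
it is the boundary of an $n$-chain $\mu_Y$. This says that $\mu_Y$ restricts to the given family,
and proves the claim.

Let $M_n$ be the colimit of the $C_Y$ with $|Y|\le n$, divided by $\bbZ$. By the claim,
$0=M_0\subseteq M_1\subseteq\cdots$ is an exhaustive filtration of $M$, and
$$M_n/M_{n-1}=\bigoplus_{|Y|=n}\coker\iota_Y.$$
The stabilizer of each $Y\neq\emptyset$ is finite. So these quotients are direct sums of modules
induced from $\bbZ$-free modules over finite subgroups. If $G$ is torsion-free, it follows that
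$M$ is free, and we are done. Assume from now on that $G$ has torsion.

\emph{Step 2: a vanishing statement.}
Let $X$ be a bounded chain complex of $\bbZ G$-modules. Suppose that over each finite subgroup $H$
it is quasi-isomorphic to a bounded complex of free $\bbZ H$-modules in degrees $\ge 0$. Then
$\Ext^i_{\bbZ G}(M,X)=0$ for $i\ge 1$.

Indeed, free $\bbZ H$-modules are coinduced from the trivial group, so Shapiro's lemma gives the
assertion for $M_n/M_{n-1}$ in place of $M$. It follows for $M_n$, and the maps
$\Ext^0(M_n,X)\to\Ext^0(M_{n-1},X)$ are onto. The Milnor sequence now gives it for $M$.

\emph{Step 3: permutation modules.}
Let $X$ be a permutation module and $i\ge 1$. If the stabilizers are finite, then $d\cdot\id_X$
factors through a free module, so $d$ annihilates $\Ext^i(M,X)$ by Step~2.

A finitely generated virtually free group acts on a tree with finite stabilizers and without
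inversions. If the stabilizers of $X$ are such groups, there is thus an exact sequence
$0\to X_1\to X_0\to X\to 0$ of permutation modules in which $X_0$ and $X_1$ have finite
stabilizers. Hence $d^2$ annihilates $\Ext^i(M,X)$.

Finally, an ascending union of subgroups $N=\bigcup_jN_j$ gives an exact sequence
$$0\to\bigoplus_j\bbZ[G/N_j]\to\bigoplus_j\bbZ[G/N_j]\to\bbZ[G/N]\to 0.$$
So $d^4$ annihilates $\Ext^i(M,X)$ if the stabilizers are locally virtually free.

\emph{Step 4: the finite subgroups.}
We use a standard argument of Brown and Quillen (compare \cite[Chapter IX]{Brown}). Let $\calf$ be
the order complex of the poset of non-trivial finite subgroups of $G$. It has dimension $<d$, and
the stabilizer of a simplex normalizes each of its vertices. By Step~3, $d^{4d}$ annihilates
$\Ext^1(M,C_*(\calf))$.

For a finite subgroup $H\ne 1$ the fixed complex $\calf^H$ is contractible, by the inclusions
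$H'\subseteq H'H\supseteq H$. Let $\calf_H$ be the union of the fixed complexes of the non-trivial
subgroups of $H$. All intersections of these complexes are again of this form, so $\calf_H$ is
acyclic. For $H=1$ let $\calf_H$ be a vertex. In both cases the augmented complex
$\widetilde C_*(\calf)$ is quasi-isomorphic over $H$ to the free complex $C_*(\calf,\calf_H)$.
By Step~2, the last term of the exact sequence
$$\Ext^1(M,C_*(\calf))\to\Ext^1(M,\bbZ)\to\Ext^2(M,\widetilde C_*(\calf))$$
vanishes. This proves the lemma.
\end{proof}

Colourings also allow us to replace the affine action of Lemma~\ref{lem:cocycle} by actions on
finitely many trees. The passage through a right-angled Artin group is in the spirit of \cite{HW}.

\begin{lemma}\label{lem:trees}
Let $G$ be finitely generated and satisfy $(*)$, and let $\Gamma$ be a cover. There are a space
$\Omega=\Omega_\Sigma$, a countable group $U$ and a homomorphism $U\to G$ with the following properties.
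\begin{enumerate}
\item $U$ acts without inversions on finitely many countable trees, and the diagonal action on
their product has finite vertex stabilizers. Finite subgroups of $U$ embed in $G$.
\item For each commutative $\bbQ$-algebra $D$ with $G$-action there is a ring homomorphism
$\rho\colon D\rtimes\Gamma\to C(\Omega,D)\rtimes U$. It is natural in $D$ and lies over the
inclusion $D\rtimes G\to C(\Omega,D)\rtimes G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $E=G\times J$ and $c$ from Lemma~\ref{lem:cocycle}. Let $A_\Sigma$ be the group generated by
$E$ subject to the relations that $(g,j)$ and $(g',j')$ commute when $g^{-1}g'\in\Sigma\cup\{1\}$.
The directed colimit of the groups $A_\Sigma\rtimes G$ is $\bbZ E\rtimes G$. Since $\Gamma$ is
finitely presented, $\gamma\mapsto(c(\gamma),\bar\gamma)$ lifts to a homomorphism
$\Gamma\to A_\Sigma\rtimes G$ for some $\Sigma$, which we fix.

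Let $\Fr(E)$ be the free group on $E$, and let $\Phi$ be the product of copies of $\Fr(E)$ indexed
by $\{1,\dots,q\}\times J$. The group $G$ acts on each factor through $E$. Let
$\pi\colon\Phi\to\bbZ E$ be the sum of the abelianization maps, and put
$$U=\{(\phi,g)\in\Phi\rtimes G\mid(\pi(\phi),g)=(c(\gamma),\bar\gamma)
\text{ for some }\gamma\in\Gamma\}.$$
The rule $(\phi,g)\cdot y=\phi\,g(y)$ defines, in each coordinate, an action without inversions on
the Cayley tree of $\Fr(E)$. Suppose that $(\phi,g)\in U$ fixes the vertex $y\in\Phi$ of the product.
Then $g$ determines $\phi$, and $g$ lies in the finite subgroup which Lemma~\ref{lem:cocycle}
associates with $w=\pi(y)$. As $\Phi$ is torsion-free, (1) follows.

For $e=(g,j)$ and $\omega\in\Omega$, let $\hat e(\omega)\in\Phi$ have entry $e$ in the coordinate
$(\omega(g),j)$ and entry $1$ elsewhere. Two distinct generators which are required to commute in
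$A_\Sigma$ are always placed in different coordinates. Hence $e\mapsto\hat e$ defines a
homomorphism $A_\Sigma\to C(\Omega,\Phi)$. It is equivariant for the action
$(gw)(\omega)=g(w(g^{-1}\omega))$. We obtain a homomorphism
$$\Gamma\to C(\Omega,\Phi)\rtimes G,\qquad\gamma\mapsto(w_\gamma,\bar\gamma),$$
with $\pi(w_\gamma(\omega))=c(\gamma)$ for all $\omega$. For $f\in D$ put
$$\rho(f\gamma)=\sum_{\phi\in w_\gamma(\Omega)}f\,1_{\{w_\gamma=\phi\}}\cdot(\phi,\bar\gamma).$$
The sum is finite, and each $(\phi,\bar\gamma)$ in it belongs to $U$. The identity
$w_{\gamma\gamma'}=w_\gamma\cdot\bar\gamma w_{\gamma'}$ shows that $\rho$ is multiplicative.
The indicator functions add up to $1$, so $\rho$ lies over the inclusion.
\end{proof}

We need three facts about Weibel's homotopy $K$-theory $\KH$.
\begin{itemize}
\item[(a)] It commutes with directed colimits of rings and agrees with $K$-theory on regular
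Noetherian rings \cite{Weibel}.
\item[(b)] Let a countable group $U$ act on a ring $D$ and, without inversions, on a countable tree.
Then there is a long exact sequence
$$\cdots\to\bigoplus_v\KH_n(D\rtimes U_v)\to\KH_n(D\rtimes U)\to
\bigoplus_e\KH_{n-1}(D\rtimes U_e)\to\cdots,$$
where $v$ and $e$ run over orbit representatives of vertices and edges, and the map from the vertex
terms is induced by the inclusions. This goes back to Bartels and L\"uck \cite[Section 11]{BL};
for the formulation with skew group rings see also \cite[Section 5]{kktrees}.
\item[(c)] For a $\bbQ$-algebra $\calt$, the Chern character $K_0(\calt)\to HP_0(\calt)$ to periodic
cyclic homology factors through $\KH_0(\calt)$ \cite{CT}. Hence so does the Hattori--Stallings trace
$K_0(\calt)\to HC_0(\calt)=\calt/[\calt,\calt]$.
\end{itemize}

\begin{lemma}\label{lem:KH}
Let a countable group $U$ act without inversions on $k$ countable trees, with finite vertex
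stabilizers on their product. Let $D$ be a commutative $\bbQ$-algebra with $U$-action such that
$D\rtimes H$ is a directed union of semisimple Artinian rings for each finite $H\subseteq U$.
Then $\calt=D\rtimes U$ has weak global dimension $\le k$. The Hattori--Stallings trace of an
idempotent matrix over $\calt$ is an integral combination of traces of idempotent matrices over
the subrings $D\rtimes H$ with $H$ finite.
\end{lemma}

\begin{proof}
Tensor a $\calt$-module $N$ with the rational cellular chain complex of the product of the trees.
This gives a resolution of $N$ of length $\le k$ by sums of modules
$\bbQ[U/H]\otimes N\cong\calt\otimes_{D\rtimes H}N$ with $H$ finite. They are flat, because
$D\rtimes H$ is von Neumann regular.

Next, $\KH_n(\calt)=0$ for $n<0$, and $\KH_0(\calt)$ is generated by the images of the groups
$K_0(D\rtimes H)$ with $H$ finite. For $k=0$ the group $U$ is finite and this follows from (a).
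For $k>0$ it holds by induction for the vertex and edge stabilizers of the last tree, and (b)
gives it for $U$. Now apply (c).
\end{proof}

In the next two lemmas $G$ is a finitely generated group which satisfies $(*)$ and the hypotheses
of Lemma~\ref{lem:measure}. We put $n_d=d^{4d+1}$.

\begin{lemma}\label{lem:integral}
Let $F$ be a field of characteristic zero with $G$-action, and put $S=F\rtimes G$ and
$S'=(\calb\otimes F)\rtimes G$.
\begin{enumerate}
\item A matrix $C$ over $S$ which is regular over $S'$ is regular over $S$.
\item For each idempotent matrix $p$ over $S$ there is $r\in n_d^{-1}\bbZ$ such that $\tau(p)-r$
is a finite sum of elements $gf-f$ with $g\in G$ and $f\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a cover $\Gamma$ and lifts $\tilde C$ and $\tilde p$ over $F\rtimes\Gamma$ such that
$\tilde C$ is regular over $(\calb\otimes F)\rtimes\Gamma$ and $\tilde p$ is idempotent. Take
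$\Omega$, $U$ and $\rho$ from Lemma~\ref{lem:trees}, and put $D=C(\Omega,F)$ and $\calt=D\rtimes U$.
For finite $H\subseteq U$, the algebra $D$ is a directed union of subalgebras $F^X$, where $X$
runs over the finite $H$-invariant clopen partitions of $\Omega$. Each $F^X\rtimes H$ is semisimple
by Maschke's theorem, so Lemma~\ref{lem:KH} applies. The map of Lemma~\ref{lem:measure} extends to
an $F$-linear $G$-equivariant map $\nu\colon D\to F$ with $\nu(1)=1$.

(1) Let $N$ be the cokernel of $\rho(\tilde C)$ over $\calt$. Its cokernel over
$(\calb\otimes D)\rtimes U$ is $\calb\otimes N$, and is projective over that ring. As a
$\calt$-module that ring is $\calb\otimes\calt$, which is free. Hence $\calb\otimes N$ is
projective over $\calt$. With $Y_j=(\calb/\bbQ)^{\otimes j}$ we have exact sequences
$$0\to Y_j\otimes N\to Y_j\otimes\calb\otimes N\to Y_{j+1}\otimes N\to 0\qquad(j\ge 0)$$
whose middle terms are projective. Since $\calt$ has finite weak global dimension, dimension
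shifting shows that $N$ is flat. Being finitely presented, it is projective.

Thus $\rho(\tilde C)$ is regular over $\calt$, and so $CX'C=C$ for some matrix $X'$ over
$D\rtimes G$. Applying $\nu$ to coefficients is an $S$-bimodule retraction $D\rtimes G\to S$.
It gives $C\nu(X')C=C$.

(2) Let $F_G$ be the $\bbQ$-vector space of coinvariants. The map
$\sum f_gg\mapsto[\nu(f_1)]$ from $D\rtimes G$ to $F_G$ vanishes on commutators, as
$\nu(f\cdot gf')=g\,\nu(f'\cdot g^{-1}f)$. Let $\theta$ be the resulting trace on matrices over
$\calt$. We have $\theta(\rho(\tilde p))=[\tau(p)]$. By Lemma~\ref{lem:KH} it suffices to show that
$\theta(p')\in n_d^{-1}\bbZ\cdot[1]$ for an idempotent $m\times m$ matrix $p'$ over some $F^X\rtimes H$.

Right multiplication by $p'$ is an idempotent endomorphism of the free $F^X$-module
$(F^X\rtimes H)^m$. In the standard basis its trace is $\sum_{h\in H}h\tau(p')$. This trace is the
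rank function of the image, so it lies in $\bbZ^X\subseteq C(\Omega,\bbZ)$. Since $H$ embeds in $G$,
$$|H|\cdot\theta(p')=\Bigl[\nu\Bigl(\sum_{h\in H}h\tau(p')\Bigr)\Bigr]\in d^{-4d}\bbZ\cdot[1],$$
and $|H|$ divides $d$.
\end{proof}

The last ingredient is Kaplansky's argument that a non-zero idempotent has positive trace.

\begin{lemma}\label{lem:chain}
Let $a_1,\dots,a_k$ be rows and $b_1,\dots,b_k$ columns of length $s$ over $\bbQ G$. If $a_ib_j=0$
for $i<j$ and $a_ib_i\ne 0$ for all $i$, then $k\le sn_d$.
\end{lemma}

\begin{proof}
Lift the rows, the columns and the equations $a_ib_j=0$ to $\bbQ\Gamma$ for a cover $\Gamma$, keeping
the same names. Form $E=G\times J$, $F$, $S$ and $\alpha$ as before Lemma~\ref{lem:kernel}. Setting all
$t_e$ equal to $1$ shows that $\alpha(a_ib_i)\ne 0$. For $1\le j\le k+1$ put
$$K_j=\{z\in S^s\mid z\alpha(b_l)=0\text{ for }j\le l\le k\}.$$
By Lemmas~\ref{lem:kernel} and~\ref{lem:integral}(1), each $K_j$ is a direct summand of $S^s$.
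Moreover $K_j\subsetneq K_{j+1}$, as $\alpha(a_j)$ lies in $K_{j+1}$ but not in $K_j$. So there are
non-zero orthogonal idempotents $p_1,\dots,p_k\in M_s(S)$. By Lemma~\ref{lem:integral}(2) we can write
\begin{equation}\label{eq:trace}
\tau(p_i)=r_i+\sum_l(g_{il}f_{il}-f_{il}),\qquad r_i\in n_d^{-1}\bbZ.
\end{equation}

Let $f\in\bbQ[t_e\mid e\in E]$ be the product of the numerators and denominators of all non-zero
$f_{il}$ and of all non-zero coefficients of the entries of the $p_i$. Let $F_0\subseteq F$ be obtained
from the polynomial ring by inverting all $gf$ with $g\in G$. Choose $\Sigma$ to contain $g^{-1}g'$
whenever $g\ne g'$ and variables $t_{(g,j)}$ and $t_{(g',j')}$ occur in $f$. Choose algebraically
independent complex numbers $\lambda_{a,j}$ for $1\le a\le q$ and $j\in J$, and send $t_{(g,j)}$ to
the function $\omega\mapsto\lambda_{\omega(g),j}$ on $\Omega=\Omega_\Sigma$. At each $\omega$, the
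variables of any translate of $f$ receive algebraically independent values. So we obtain an
equivariant ring homomorphism $F_0\to C(\Omega,\bbC)$.

The space $\Omega$ carries an invariant Borel probability measure $\mu$. To construct it, label the
elements of $G$ independently and uniformly in $[0,1]$, and give each vertex the least colour not used
by its neighbours of smaller label. This is well defined almost surely, because the degrees are bounded
and hence there is almost surely no infinite path with decreasing labels.

We now map the $p_i$ to matrices over the von Neumann algebra crossed product of $L^\infty(\Omega,\mu)$
by $G$, which has the faithful trace $\sum f_gg\mapsto\int f_1\,d\mu$. Their images are orthogonal
idempotents. They are non-zero, since the non-zero coefficients of the $p_i$ are units of $F_0$.
By \eqref{eq:trace} their traces are the $r_i$. An idempotent in a von Neumann algebra is similar to a
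projection, so $r_i>0$ and $\sum r_i\le s$. Hence $r_i\ge 1/n_d$ for all $i$, and $k\le sn_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Virtually free groups have $\hd_\bbQ\le 1$ by transfer, and this inequality passes to directed unions.
So (1) implies (2). Clearly (2) implies (3) and (4). If $k$ has characteristic zero and $M$ is a
$\bbQ G$-module, then $k\otimes_\bbZ M$ is a non-empty direct sum of copies of $M$. So (3) implies (2).

It remains to show that (4) implies (1). We use induction on a common multiple $d$ of the orders of
the finite subgroups. Condition $(*)$ passes to subgroups by restriction, so we may assume that $G$ is
generated by $s<\infty$ elements. It also passes to the quotient by a finite normal subgroup $H$, since
taking $H$-invariants is exact over $\bbQ$ and preserves flatness. If $H\subseteq G$ is finite and
non-trivial, the orders of the finite subgroups of $N_G(H)/H$ divide $d/|H|$. By induction this quotient
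is locally virtually free, and hence so is $N_G(H)$. Thus Lemma~\ref{lem:chain} applies to $G$.
(For $d=1$ the condition on normalizers is vacuous.)

We claim that there is a cover $\Gamma$ such that every homomorphism $\bbQ G^s\to\bbQ G$ which vanishes
on $P_\Gamma$ vanishes on $P$. Suppose not. Given $a_1,\dots,a_{j-1}\in P$, choose $\Gamma$ with all of
them in $P_\Gamma$. There are then a column $b_j$ with $P_\Gamma b_j=0$ and a row $a_j\in P$ with
$a_jb_j\ne 0$. Continuing in this way contradicts Lemma~\ref{lem:chain}.

Apply Lemma~\ref{lem:cocycle} to this cover. By the claim, $c$ descends to a cocycle $G\to\bbZ E$.
The affine action $g\cdot w=c(g)+gw$ has finite stabilizers.

By Linnell's accessibility theorem~\cite{Linnell}, a finitely generated group whose finite subgroups
have bounded order is the fundamental group of a finite graph of groups with finite edge groups, in
which each vertex group $G_v$ is finitely generated and has at most one end. For such a vertex group
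$H^1(G_v;\bbZ G_v)=0$. As $G_v$ is finitely generated and $\bbZ E$ is free over $\bbZ G_v$, also
$H^1(G_v;\bbZ E)=0$. Hence $G_v$ has a fixed point in the affine action, and is finite. So $G$ is the
fundamental group of a finite graph of finite groups, and is virtually free \cite[II.2.6]{Serre}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsionfree}]
Locally free groups have $\hd_k\le 1$ for every $k$. The converse follows from Theorem~\ref{the:main},
since a finitely generated torsion-free virtually free group is free~\cite{Stallings}. A group with
$\hd_\bbZ\le 1$ is torsion-free, which gives Conjecture~\ref{con:Bieri}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Bredon}]
Flat Bredon modules are directed colimits of finitely generated free ones \cite[Theorem 3.2]{Nucinkis}.
Evaluating such a module at $G/1$ and tensoring with $\bbQ$ gives a directed colimit of sums of modules
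$\bbQ[G/H]$ with $H$ finite, which is flat over $\bbQ G$. Hence $\hd_\bbQ G\le 1$, and
Theorem~\ref{the:main} applies. Groups of type Bredon-$FP_1$ are finitely generated and have finitely
many conjugacy classes of finite subgroups.
\end{proof}

\begin{remark}
Condition $(*)$ also has a geometric source: it holds for every finitely generated group of asymptotic
dimension $\le 1$, so Theorem~\ref{the:main} covers these groups as well. Given a cover $\Gamma$,
partition $G$ into uniformly bounded sets so that every translate of a relator loop of $\Gamma$ meets at
most two of them. Choose a base point in each set, and let $b(g)$ be that of the set containing $g$.
Choose geodesic chains $[g,h]=-[h,g]$. Let $\varphi$ be the $\bbQ$-linear map sending an edge from $g$
to $h$ to
$$[g,b(g)]+[b(g),b(h)]+[b(h),h].$$
Then $\partial\varphi=\partial$ and $\varphi(P_\Gamma)=0$. The rule $z\mapsto(g\mapsto g\varphi(g^{-1}z))$
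factors the natural map $\bbQ G^s/P_\Gamma\to\calb\otimes I$ through the free module
$\calb\otimes\bbQ G^s$. Passing to the colimit over $\Gamma$, we see that
$H_1(G;X\otimes I)\to H_1(G;X\otimes\calb\otimes I)$ is zero for every $\bbQ G$-module $X$. For
$X=X'\otimes\calb$ this map is split injective, by the multiplication of $\calb$. Hence
$\calb\otimes I$ is flat, and $\calb\supseteq\bbQ$ has flat dimension $\le 1$.
\end{remark}


\end{document}
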